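\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\EX{\mathbf E}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\def\tr{{\rm tr}\,}
\def\eps{\varepsilon}
\def\hf{{\textstyle\frac12}}
\def\one{\mathbf 1}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\title[Simple roots of $\zeta(s)=a$]{More than $88\%$ of the roots of $\zeta(s)=a\neq 0$ are simple}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show unconditionally that, for every complex $a\neq0$, at least $88.12\%$ of the nontrivial roots of $\zeta(s)=a$ are simple. The proof rests on a restriction which the functional equation imposes on multiple roots, and on a mollifier for double zeros at Gram points. Under the Riemann hypothesis the proportion exceeds $90\%$. It is $100\%$ if, in addition, the zeros do not concentrate at certain shifted Gram points.
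\end{abstract}

\maketitle

{\small\noindent{\sc Keywords:} Riemann zeta-function, simple $a$-points, Gram points, mollifiers}

\section{Introduction and statement of the main results}

Let $a$ be a complex number. The solutions $\rho_a=\beta_a+i\gamma_a$ of $\zeta(s)=a$ are known as $a$-points, and as nontrivial $a$-points if $\beta_a>0$. Denote by $N_a(T)$ the number of nontrivial $a$-points with $0<\gamma_a\le T$, counted with multiplicity, and by $N_a^*(T)$ the number of simple ones among them. For the nontrivial zeros we write $\rho=\beta+i\gamma$ and $N(T)=N_0(T)$. By a theorem of Landau (see \cite{gs}),
$$
N_a(T)\sim N(T)\sim\frac{T}{2\pi}\log T .
$$

Garunk\v stis \& Steuding \cite{gs} evaluated the sum of $\zeta'(\rho_a)$ and deduced that $N_a^*(T)\to\infty$ for every $a$. They conjectured that $N_a^*(T)\sim N_a(T)$. Gonek, Lester \& Milinovich \cite{glm} obtained a positive proportion of simple $a$-points under unproved hypotheses. They also have an unconditional result for fixed strips to the right of the critical line, which contain only $O(T)$ of the $a$-points. See Hu \& Wu \cite{hw} for related work on Dirichlet $L$-functions.

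For $a=0$, an argument found by Claude and communicated by Alp\"oge \& Furman \cite{af} has removed the Riemann hypothesis from Montgomery's pair correlation method \cite{mont}; a second proof is due to Lamzouri \cite{lam}. It shows that a proportion of at least $2-C_0$ of the zeros are simple, where
$$
C_0=\frac12+\frac1{\sqrt2}\cot\frac1{\sqrt2}=1.327499\ldots
$$
is the constant of Montgomery and Taylor. Later refinements give $67.35\%$ unconditionally \cite{kn} and a little over $71\%$ under the Riemann hypothesis \cite{xu}. We prove considerably more for all other values.

\begin{Theorem}\label{main}
Let $a\neq0$ be fixed. Then
$$
\liminf_{T\to\infty}\frac{N_a^*(T)}{N_a(T)}>0.8812 .
$$
\end{Theorem}

Our starting point is a dichotomy due to Selberg \cite{sel}. For about half of all $t$ the zeta-function is very small near $\frac12+it$, and the $a$-points at this height lie well to the left of the critical line. These turn out to be simple. For the other half it is very large, and the $a$-points stay close to the zeros. If one used only the isolated zeros there, a proportion $\kappa$ of such zeros would lead to $\frac12(1+\kappa)$. This is below $0.86$ even for the conditional value of $\kappa$ quoted above.

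We go further by showing that clusters of zeros produce simple $a$-points too. Write $a=|a|e^{i\phi}$, let $Z(t)=e^{i\vartheta(t)}\zeta(\frac12+it)$ be Hardy's function, and call the solutions $g>10$ of
$$
\vartheta(g)+\phi\in\pi\Z
$$
{\it shifted Gram points}. Lester \cite{les} used these points to study $a$-points on the critical line. We find that, where $\zeta$ is large, a double zero on the line splits into two simple $a$-points unless it is close to a shifted Gram point. The exceptional case is controlled by the method behind the next result.

\begin{Theorem}\label{gram}
Let $\phi$ be fixed. For all large $T$, at most $0.0963\,N(T)$ shifted Gram points $g\le T$ satisfy $\zeta(\frac12+ig)=\zeta'(\frac12+ig)=0$.
\end{Theorem}

\noindent The pair correlation method gives $\frac12(C_0-1)=0.1637\ldots$ here. We use two-sided mollifiers in the manner of Michel \& VanderKam \cite{mv}, with an additional piece akin to those of Bui \cite{bui} and Bui, Conrey \& Young \cite{bcy}.

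We have not been able to prove the conjecture of \cite{gs} unconditionally. However, it follows for $a\ne0$ from hypotheses which do not require almost all zeros to be simple.

\begin{Theorem}\label{rh}
Assume the Riemann hypothesis and let $a\neq0$. Then $N_a^*(T)>0.9\,N_a(T)$ for all large $T$. If moreover
\begin{equation}\label{hyp}
\lim_{\eta\to0}\limsup_{T\to\infty}\frac{\#\{0<\gamma\le T:|\sin(\vartheta(\gamma)+\phi)|<\eta\}}{N(T)}=0,
\end{equation}
then $N_a^*(T)\sim N_a(T)$.
\end{Theorem}

\noindent Condition (\ref{hyp}) holds for every $\phi$ if the numbers $\vartheta(\gamma)/\pi$ are uniformly distributed modulo one.
\medskip

Section 2 contains the local analysis of the $a$-points and a weighted form of the pair correlation method. The mollifier is constructed in Section 3, where Theorem \ref{gram} is proved. Theorems \ref{main} and \ref{rh} are deduced in Sections 4 and 5, and we close with a few remarks. Standard facts on $\zeta(s)$ are taken from Titchmarsh \cite{titch}.

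\section{Preliminaries}

Let $s=\sigma+it$ and $L=\log T$. Zeros are counted with multiplicity. Fix a smooth $\Phi\ge0$ with support in $[1,2]$ and integral one. We write $\P$ and $\E$ for probability and mean with respect to $\Phi(t/T)\,dt/T$, and
$$
\langle H\rangle=\frac{2\pi}{TL}\sum_g\Phi(g/T)H(g)
$$
for the mean over the shifted Gram points. Near a given $t$ we use the coordinate $z$ defined by $s=\frac12+i(t+2\pi z/L)$. The zero $\rho$ has coordinate $z_\rho$, and the set of the $z_\rho$ is symmetric about the real axis. The $a$-points correspond to the zeros of $Z_t-b_t$, where
$$
Z_t(z)=Z(t+2\pi z/L),\qquad b_t(z)=ae^{i\vartheta(t+2\pi z/L)}=ae^{i\vartheta(t)}e^{i\pi z}+o(1)
$$
for bounded $z$. Given a fixed integer $K\ge2$, the {\it window} of $t$ is the strip $-1\le\Re z\le K+1$. Let $\mathcal S(t)$ be the number of simple nontrivial $a$-points in the window and $n^+(t)$ the number of $z_\rho$ in it. Let $n(t)$ be the number of $z_\rho$ with $0\le\Re z_\rho\le K$.

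We need three known results. The first is Fujii's bound (\cite{fujii}; see the notes to Chapter 9 of \cite{titch}) that the mean square of $\arg\zeta(\frac12+i(t+h))-\arg\zeta(\frac12+it)$ over $[0,T]$ is $\ll\log(3+hL)$ for $0\le h\le1$. It gives, for large $T$,
\begin{equation}\label{fuj}
\E|n(t)-K|^2+\E|n^+(t)-K|^2\ll\log K .
\end{equation}
The second is Jutila's theorem \cite{jut} that, for any fixed $c<1$ and uniformly in $\frac12\le\sigma\le1$, there are $\ll T^{1-c(\sigma-1/2)}L$ zeros with $\beta>\sigma$ and $0<\gamma\le T$. Integrating termwise, we deduce for fixed $\lambda<1$ and $|x|\le L$ that
\begin{equation}\label{jut}
\E\sum_\rho\frac{T^{\lambda|\beta-1/2|}}{(1+|\Re z_\rho-x|)^2}\ll1 .
\end{equation}
The third is the twisted second moment. Let $\Psi$ be supported in $[T,2T]$ with $\Psi^{(j)}\ll_jT^{-j}$. Let $h,k$ be coprime with $hk\le T^{1-\eta}$ for a fixed $\eta>0$, and let $\alpha,\alpha'\ll1/L$ with $|\alpha+\alpha'|\gg1/L$. Then
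\begin{align}\label{twist}
&\int\Psi(t)\Big(\frac hk\Big)^{-it}\zeta(\hf+\alpha+it)\zeta(\hf+\alpha'-it)\,dt\\
&=\int\Psi(t)\Big\{\frac{\zeta(1+\alpha+\alpha')}{h^{1/2+\alpha'}k^{1/2+\alpha}}+\Big(\frac t{2\pi}\Big)^{-\alpha-\alpha'}\frac{\zeta(1-\alpha-\alpha')}{h^{1/2-\alpha}k^{1/2-\alpha'}}\Big\}dt+O(T^{1/2+\epsilon}).\nonumber
\end{align}
This is Lemma 5 of Young \cite{young}, after the line of integration in its diagonal terms has been moved to real part $-\frac12+\epsilon$.
\medskip

The size of $\zeta$ near $\frac12+it$ will be measured by
$$
P(t)=\sum_{p\le y}\frac{\cos(t\log p)}{\sqrt p},\qquad\mbox{where}\quad y=T^{1/\log L};\qquad\mbox{put}\quad V^2=\frac12\sum_{p\le y}\frac1p .
$$
Let $X(p)$ be independent random variables, uniformly distributed on the unit circle. Extend $X$ completely multiplicatively and write $\EX$ for the expectation. For a finite sum $D(t)=\sum c_{h,k}(h/k)^{-it}$ put $D_X=\sum c_{h,k}X(h)\overline{X(k)}$. Integration by parts shows that, for all fixed $\eta,A>0$,
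\begin{equation}\label{diag}
\E(h/k)^{-it}=\EX X(h)\overline{X(k)}+O(T^{-A})\qquad\mbox{if}\quad\min(h,k)\le T^{1-\eta}.
\end{equation}
The letter $Q$ always denotes a fixed polynomial. We write $\mathcal N(Q)$ for its integral against the standard Gaussian measure, and $q_\eps$ for the Gaussian measure of $[\eps,\infty)$.

\begin{Lemma}\label{mom}
Let $U=U_T\ge0$ satisfy $\E[U\,Q(P/V)]\to c\,\mathcal N(Q)$ for every $Q$. Then $\E[U\one_{\pm P\ge\eps V}]\to cq_\eps$ for every $\eps\ge0$. The same holds with $\langle\cdot\rangle$ in place of $\E$. In particular, $\P(\pm P\ge\eps V)\to q_\eps$.
\end{Lemma}

\noindent{\bf Proof.} Apply the method of moments to the distribution of $P/V$ weighted by $U$. For $U=1$ the hypothesis follows from (\ref{diag}), since $\EX e^{\xi P_X/V}\to e^{\xi^2/2}$ locally uniformly in complex $\xi$.
\medskip

The next lemma contains the restriction on multiple $a$-points. Let $F_j$ and $b_j$ be holomorphic in a domain symmetric about $\R$, with $F_j$ real on $\R$. Suppose that, locally uniformly,
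$$
F_j/M_j\to F\not\equiv0\qquad\mbox{and}\qquad b_j(z)\to b(z)=b_0e^{i\pi z},
$$
where $0<M_j\to\infty$ and $b_0\ne0$. If $\xi$ is a zero of $F$ of multiplicity $m$, then exactly $m$ zeros of $F_j-b_j$ tend to $\xi$. Let $S_\xi$ be the number of simple ones among them. We call $\xi$ {\it special} if both $\xi$ and $b(\xi)$ are real.

\begin{Lemma}\label{cluster}
For large $j$ the following statements hold.

{\rm(i)} If $\xi$ is real and not special, then $S_\xi\ge1$, and $S_\xi=2$ if $m=2$.

{\rm(ii)} If $\xi$ is not real, then $S_\xi+S_{\bar\xi}\ge2$.

{\rm(iii)} If $\xi$ is special and $m$ is odd, then $S_\xi\ge1$.

{\rm(iv)} If all zeros of the $F_j$ are real and $\xi$ is not special, then $S_\xi=m$.
\end{Lemma}

\noindent{\bf Proof.} We may assume $m\ge2$. Put $b_j^*(z)=\overline{b_j(\bar z)}$ and $D_j=b_j^*-b_j$. The limit $D$ of $D_j$ has only simple zeros, and $D(\xi)=0$ exactly when $\xi$ is special. Consider
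$$
Y_j=(F_j-b_j)'D_j-(F_j-b_j)D_j'=(F_j-b_j^*)'D_j-(F_j-b_j^*)D_j' .
$$
If $F_j-b_j$ has a zero of order $l\ge2$ at $z$, then $F_j-b_j^*$ has one of order $l$ at $\bar z$. Hence $Y_j$ vanishes to order at least $l-1$ at both points. No point near $\xi$ is a multiple zero of both functions, for it would be a multiple zero of $D_j$.

Let $r_\xi$ be the sum of $l-1$ over the distinct zeros of $F_j-b_j$ tending to $\xi$. We have shown that at least $r_\xi+r_{\bar\xi}$ zeros of $Y_j$ tend to $\xi$. Now $Y_j/M_j\to F'D-FD'$. This function vanishes at $\xi$ to order exactly $m$ if $\xi$ is special, and exactly $m-1$ otherwise. Thus $r_\xi+r_{\bar\xi}\le m$ in the first case and $r_\xi+r_{\bar\xi}\le m-1$ in the second. Since $S_\xi\ge m-2r_\xi$, we obtain (i)--(iii).

For (iv), suppose that multiple zeros $z_j$ of $F_j-b_j$ tend to $\xi$ along a subsequence. Write $F_j=U_j\prod_{l\le m}(z-x_l)$ with real $x_l\to\xi$. Then $U_j/M_j$ tends to a function which is real and nonzero at $\xi$. The numbers $(F_j'/F_j)(z_j)=(b_j'/b_j)(z_j)$ are bounded. Taking imaginary parts gives $|\Im z_j|\sum_l|z_j-x_l|^{-2}\ll1$, so $\Im z_j=o(|z_j-x_l|)$ for each $l$. Therefore the argument of $F_j(z_j)=b_j(z_j)$ tends to $0$ modulo $\pi$, and $\xi$ is special.
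\medskip

We now give Selberg's dichotomy the form we need. Local approximations of a similar kind were used by Bombieri \& Hejhal \cite{bh}.

\begin{Lemma}\label{local}
Fix $K$ and $0<\delta,\eps<\frac1{10}$. There are $R>0$ and sets $\mathcal G_T\subset[T,2T]$, with $\P(\mathcal G_T)\ge1-\delta$, such that the following holds for large $T$.

{\rm(i)} If $t\in\mathcal G_T$, then all $z_\rho$ in the window satisfy $|\Im z_\rho|\le R-1$, and $|P(t+2\pi x/L)-P(t)|\le1$ for $-1\le x\le K+1$.

{\rm(ii)} If $t\in\mathcal G_T$ and $P(t)\le-\eps V$, then $\mathcal S(t)\ge(1-2\delta)K-1$.

{\rm(iii)} Every sequence of pairs $(T,t)$ with $T\to\infty$, $t\in\mathcal G_T$ and $P(t)\ge\eps V$ has a subsequence along which $Z_t/M_t\to F\not\equiv0$ for some $0<M_t\to\infty$. The convergence is locally uniform in the rectangle $\mathcal D$ given by $-1<\Re z<K+1$, $|\Im z|<R+1$.
\end{Lemma}

\noindent{\bf Proof.} Let $x=T^{1/10}$. Selberg's identity (\cite{titch}, Theorem 14.20, which is unconditional) gives, for $\sigma\ge\frac12$ and $\Im s\asymp T$,
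$$
\frac{\zeta'}{\zeta}(s)=-D(s)+\frac1{\log x}\sum_\rho\frac{x^{\rho-s}-x^{2(\rho-s)}}{(s-\rho)^2}+O(x^{1/2-\sigma}).
$$
Here $D(s)=\sum_{n<x^2}\Lambda_x(n)n^{-s}$, with $0\le\Lambda_x\le\Lambda$ and $\Lambda_x(n)=\Lambda(n)$ for $n\le x$. Hence
\begin{equation}\label{selb}
\frac{\zeta'}{\zeta}(s)+D(s)\ll x^{1/2-\sigma}\Big(1+L\sum_\rho\frac{T^{|\beta-1/2|/2}}{|z-z_\rho|(1+|z-z_\rho|)}\Big).
\end{equation}

By (\ref{jut}) we have $\sum_\rho T^{|\beta-1/2|/2}(1+|\Re z_\rho|)^{-2}\le B=B(\delta)$ outside a set of probability $\delta/4$. This bounds $|\Im z_\rho|$ in the window in terms of $B$ and $K$. Let $\mathcal H$ be the half-strip $0\le\Re z\le K$, $\Im z\le-R$, which lies to the right of the critical line. If $R$ is large, then $\mathcal H$ is free of zeros, and on $\mathcal H$ the right-hand side of (\ref{selb}) is $O_{B,K}(Lx^{1/2-\sigma})$.

The mean value theorem for Dirichlet polynomials gives $\E|D|\ll L/(1+|\Im z|)$ for $\Im z\le0$. Take $R\ge K$ and apply the sub-mean value inequality around the boxes $2^jR\le-\Im z\le2^{j+1}R$ of $\mathcal H$. This yields $\E\sup_{\mathcal H}|D|\ll L/R$. We can therefore fix $R$ so that, after removing another set of probability $\delta/4$,
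\begin{equation}\label{small}
|\zeta'/\zeta|\le\delta L\qquad\mbox{on }\mathcal H .
\end{equation}

Let $s_0$ correspond to $z=-iR$. Integrating (\ref{selb}) horizontally gives
$$
\log|\zeta(s_0)|=\Re\sum_{1<n<x^2}\frac{\Lambda_x(n)}{n^{s_0}\log n}+O(1).
$$
The main term differs from $P(t)$ by a quantity of mean square $O(\log\log L)$. Thus, outside a set of probability $o(1)$, we obtain from (\ref{small}) that
\begin{equation}\label{size}
\log|\zeta|=P(t)+o(V)\qquad\mbox{for}\quad0\le\Re z\le K,\ -R-1\le\Im z\le-R .
\end{equation}
The mean of $|P'|$ is $O(\log y)=o(L)$, so the second part of (i) also fails with probability $o(1)$ only. Finally, (\ref{selb}) and Markov's inequality show that $\iint_{\mathcal D}|Z_t'/Z_t|\ll1$ outside a further set of probability $\delta/4$; by symmetry it suffices to treat the lower half of $\mathcal D$. Let $\mathcal G_T$ be the remaining set. Then (i) holds.

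For (ii) consider the rectangle $0\le\sigma\le\frac12-2\pi R/L$, $t\le\Im s\le t+2\pi K/L$. By (\ref{small}) and the functional equation, $|\zeta'/\zeta+L|\le2\delta L$ there. We have $|\zeta|>|a|$ on the left edge, and $|\zeta|<|a|$ on the right edge by (\ref{size}). So the set $|\zeta|=|a|$ is a smooth curve $\sigma(u)+iu$ joining bottom and top. Along it the derivative of $\log\zeta$ is $(\sigma'(u)+i)\zeta'/\zeta$. This is purely imaginary and has modulus at least $(1-2\delta)L$. Hence $\arg\zeta$ changes monotonically by at least $2\pi(1-2\delta)K$. As $\zeta'\ne0$ in the rectangle, (ii) follows.

For (iii) let $\log M_t$ be the mean of $\log|Z_t|$ over $\mathcal D$. Poincar\'e's inequality gives $\iint_{\mathcal D}\big|\log|Z_t/M_t|\big|\ll1$. By subharmonicity the functions $Z_t/M_t$ are locally bounded, and the same estimate excludes the limit zero. Since $|Z_t|\asymp|\zeta|$ on $\mathcal D$, comparison with (\ref{size}) shows that $\log M_t=P(t)+o(V)\to\infty$. Montel's theorem completes the proof.
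\medskip

The last two lemmas adapt the method of \cite{af}. We have to distinguish double from triple zeros, and to restrict $t$ to the set where $P$ is large. We write $\|\cdot\|_1$ for the trace norm, and put $\chi(x)=6x-x^2$ for $x\le3$ and $\chi(x)=9$ for $x\ge3$.

\begin{Lemma}\label{matrix}
Let $W=\sum_im_iv_iv_i^{\mathsf T}+B+E$, where $m_i\ge0$, the $v_i$ are real vectors of norm at most one, and $B,E$ are real symmetric matrices. If $B$ has at most $r$ positive eigenvalues, then
$$
\tr(6W-W^2)\le\sum_i\chi(m_i)+9r+6\|E\|_1 .
$$
\end{Lemma}

\noindent{\bf Proof.} The function $\chi$ is nondecreasing and concave, and $6x-x^2\le\chi(x)\le6x$. Let $M$ have as columns the vectors $\sqrt{m_i}v_i$ and the columns of $E_+^{1/2}$, where $E_+$ is the positive part of $E$. Then $W\le MM^{\mathsf T}+B$. By Weyl's inequality the $(i+r)$-th largest eigenvalue of $W$ is at most the $i$-th largest one of $MM^{\mathsf T}$. Hence
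$$
\tr\chi(W)\le9r+\tr\chi(MM^{\mathsf T})=9r+\tr\chi(M^{\mathsf T}M).
$$
By concavity the last trace is at most the sum of $\chi$ over the diagonal entries of $M^{\mathsf T}M$. This gives the assertion.
\medskip

Let $f$ be smooth, real and even, with support in $[-\frac\lambda2,\frac\lambda2]$ for some $\lambda<1$ and with $\int f^2=1$. Put
$$
C_f=\int f^4+\iint|u-v|f(u)^2f(v)^2\,du\,dv .
$$
If $f^2$ approximates a multiple of $\cos(\sqrt2u)$ on $[-\frac12,\frac12]$, then $C_f$ is arbitrarily close to $C_0$ (see \cite{af}, Section 5). With $\hat f(z)=\int f(u)e^{-2\pi iuz}du$ define
$$
v_z=(\hat f(z-j))_{1\le j\le K},\qquad W=\sum_\rho v_{z_\rho}v_{z_\rho}^{\mathsf T},\qquad\mathcal E(t)=\sum_{\Re z_\rho\notin[0,K]}\|v_{z_\rho}\|^2 .
$$
The matrix $W=W(t)$ is real symmetric, and Parseval's identity gives $\|v_z\|\le1$ for real $z$.

\begin{Lemma}\label{weil}
We have $\E\,\mathcal E(t)\ll1$ for large $T$, with a constant independent of $K$, and
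$$
\E\big[\tr(6W-W^2)\one_{P\ge\eps V}\big]\ge(6-C_f)q_\eps K+o(1).
$$
\end{Lemma}

\noindent{\bf Proof.} The first claim follows from $\hat f(z)\ll e^{\pi\lambda|\Im z|}(1+|z|)^{-2}$ and (\ref{jut}) with $x=0$ and $x=K$.

Let $H_{jk}(z)=\hat f(z-j)\hat f(z-k)$. Its Fourier transform is supported in $[-\lambda,\lambda]$. The explicit formula and Stirling's formula give
$$
W_{jk}=\hat H_{jk}(0)-\frac2L\Re\sum_n\frac{\Lambda(n)}{n^{1/2+it}}\hat H_{jk}\Big(\frac{\log n}L\Big)+o(1).
$$
In computing the first two moments of the sum with weight $Q(P/V)$ we may replace $n^{-it}$ by $X(n)$, in view of (\ref{diag}). The powers of the primes $p\le y$ then contribute a random variable whose fourth moment is $O((\log y/L)^4)=o(1)$. The remaining terms have mean zero and are independent of $P_X$. By the prime number theorem,
$$
\E\big[(W_{jk}-3\delta_{jk})^2Q(P/V)\big]\to\mathcal N(Q)\Big((\hat H_{jk}(0)-3\delta_{jk})^2+\int|u||\hat H_{jk}(u)|^2du\Big).
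$$
Now $\hat H_{jj}(0)=1$, and $\sum_{k\in\Z}|\hat H_{jk}(u)|^2=(f^2*f^2)(u)$ by Parseval's identity. So the brackets add up to at most $(3+C_f)K$. It remains to apply Lemma \ref{mom} to $\tr(W-3)^2=9K-\tr(6W-W^2)$.

\section{Proof of Theorem \ref{gram}}

We shall need all mean values with the weight $Q(P/V)$. Put $\omega=e^{-i\phi}$ and
$$
\mathcal Z(w)=\omega e^{w/2}\zeta(\hf+it+w/L).
$$
The two halves of the approximate functional equation are modelled by
$$
A_\nu(u)=\omega^\nu e^{\nu u/2}\prod_p\Big(1-\frac{X(p)^\nu}{p^{1/2+\nu u/L}}\Big)^{-1}\qquad(\nu=\pm1,\ \nu\,\Re u>0).
$$
These products and their reciprocals converge in mean of every finite order, uniformly on vertical lines. Note that $\overline{A_\nu(u)}=A_{-\nu}(-\bar u)$. Expectations which involve $A_\nu(w)$ for other $w$ are defined by meromorphic continuation.

\begin{Lemma}\label{transfer}
Let $D=\sum c_{h,k}(h/k)^{-it}$, where $hk\le T^{1-\eta}$ and $\sum|c_{h,k}|\ll T^{1/2-\eta}$ for a fixed $\eta>0$. Then, uniformly for $|w|=\frac12$ and $|w'|=\frac13$,
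\begin{align*}
\langle D\rangle&=(1+o(1))\,\EX D_X+o(1),\\
\langle\mathcal Z(w)D\rangle&=\sum_\nu(1+o(1))\,\EX[A_\nu(w)D_X]+o(1),\\
\langle\mathcal Z(w)\overline{\mathcal Z(w')}D\rangle&=\sum_{\nu,\nu'}(1+o(1))\,\EX[A_\nu(w)\overline{A_{\nu'}(w')}D_X]+o(1).
\end{align*}
\end{Lemma}

\noindent{\bf Proof.} Poisson summation in the variable $(\vartheta(t)+\phi)/\pi$ gives
$$
\langle H\rangle=\sum_{j\in\Z}\frac{\omega^{-2j}}T\int\Psi(t)H(t)e^{2ij\vartheta(t)}dt,\qquad\Psi(t)=\Phi(t/T)\frac{2\vartheta'(t)}L,
$$
and $2\vartheta'(t)=L+O(1)$. Consider the third formula, and put $\alpha=w/L$, $\alpha'=\bar w'/L$. Before summing, replace each zeta-factor by a smoothly truncated Dirichlet series of length $T^{1+\eta/2}$; the error is $O(T^{-A})$. All frequencies in $H$ are then at most $(2-\eta/2)L$ in modulus. Repeated integration by parts shows that a term with $|j|\ge2$ is $O((|j|T)^{-A})$. In the other three terms we restore the zeta-factors.

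For $j=0$ we apply (\ref{twist}). Its two main terms give the cases $\nu=\nu'=1$ and $\nu=\nu'=-1$, because $(t/2\pi)^{-\alpha-\alpha'}=e^{-w-\bar w'}(1+O(1/L))$. For $j=-1$ we use
$$
e^{-2i\vartheta(t)}\zeta(\hf+\alpha'-it)=(t/2\pi)^{-\alpha'}\zeta(\hf-\alpha'+it)(1+O(1/T)).
$$
Expanding both zeta-factors again leads to terms $(mnh/k)^{-it}$. As in (\ref{diag}), only those with $mnh=k$ survive. This is the case $(\nu,\nu')=(1,-1)$. Likewise $j=1$ gives $(\nu,\nu')=(-1,1)$. The factors $1+o(1)$ do not depend on $h,k$, and the total error is $\ll T^{-1/2+\epsilon}\sum|c_{h,k}|=o(1)$.

The other formulas follow in the same way. In the first one only $j=0$ contributes. In the second one only $j=0$ and $j=1$ contribute, and they give $\nu=1$ and $\nu=-1$.
\medskip

From now on each complex variable carries a sign. If $z$ has sign $\nu$ and $u$ has sign $\nu'$, put
$$
\Gamma(z,u)=\frac{\nu}{z-u}\,\frac{A_{\nu'}(u)}{A_\nu(z)},\qquad C(z,u)=\one_{\nu=\nu'}\frac{\nu e^{\nu(u-z)/2}}{z-u}.
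$$
For $0\le n,n'\le2$ let $\mathcal R=\det(\Gamma(z_i,u_j))_{i,j\le n}$ and $\mathcal R'=\det(\Gamma(z_i',u_j'))_{i,j\le n'}$. The variables $z_i,z_i'$ have real part $\pm2$, and $u_2,u_2'$ have real part $\pm1$, in each case according to their signs. Further $|u_1|=\frac12$ and $|u_1'|=\frac13$, with arbitrary signs. The following lemma is an analogue of the determinantal formulas for ratios of characteristic polynomials (see Borodin, Olshanski \& Strahov \cite{bos}).

\begin{Lemma}\label{det}
The mean $\EX[\mathcal R\overline{\mathcal R'}Q(P_X/V)]$ is bounded by a fixed polynomial in the moduli of the variables. It tends locally uniformly to $\mathcal N(Q)\det(C(\cdot,\cdot))$, where the rows and the columns are indexed by
$$
z_1,\dots,z_n,-\bar u_1',\dots,-\bar u_{n'}'\qquad\mbox{and}\qquad u_1,\dots,u_n,-\bar z_1',\dots,-\bar z_{n'}',
$$
respectively. In this determinant $-\bar u_j'$ and $-\bar z_i'$ keep the signs of $u_j'$ and $z_i'$.
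\end{Lemma}

\noindent{\bf Proof.} Apart from the signs of the $z_i,z_i'$, the product $\mathcal R\overline{\mathcal R'}$ consists of the Cauchy determinants $\det(1/(z_i-u_j))$ and $\det(1/(\bar z_i'-\bar u_j'))$ and a product $\Pi=\prod_iA_{\nu_i}(v_i)^{e_i}$, where $e_i=\pm1$ and $\sum e_i=0$. Put
$$
\kappa=\sum_{\nu_i=1}e_i,\qquad a_p^\pm=\sum_{\nu_i=\pm1}e_ip^{\mp v_i/L},\qquad\xi_p=\frac{\xi}{2V}\one_{p\le y}\quad(|\xi|\le1).
$$
The Euler factor of $\EX[\Pi e^{\xi P_X/V}]$ at $p$ is $1+(a_p^++\xi_p)(a_p^-+\xi_p)/p+O(p^{-3/2})$. Hence this expectation equals
$$
\omega^{2\kappa}e^{\xi^2/2}\exp\Big(\sum_i\frac{\nu_ie_iv_i}2+\sum_p\frac{\xi_p(a_p^++a_p^-)}p\Big)\prod_{\nu_i=1,\ \nu_j=-1}\zeta\Big(1+\frac{v_i-v_j}L\Big)^{e_ie_j}
$$
times a product of factors $1+O(p^{-3/2})$. This formula also provides the continuation. Each difference $v=v_i-v_j$ which occurs has $\Re v\ge\frac12$ or $\frac16\le|v|\le1$, so $\zeta(1+v/L)^{\pm1}\ll L^{\pm1}(1+|v|)^2$. The total power of $L$ is $L^{-\kappa^2}$.

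If $\kappa\ne0$, the sum over $p$ is $O(V)$ and the expectation tends to zero. The determinant in the lemma vanishes too, since its numbers of rows and of columns with sign $1$ differ.

If $\kappa=0$, then $a_p^\pm\ll\min(1,\max|v_i|\log p/L)$. The sum over $p$ is therefore $\ll V^{-1}\log(2+\max|v_i|)$. Each of the factors $1+O(p^{-3/2})$ tends to one. In both cases Cauchy's formula in $\xi$ gives the polynomial bound, and for $\kappa=0$ it gives
\begin{equation}\label{ratio}
\EX[\Pi\,Q(P_X/V)]\to\mathcal N(Q)\,e^{\sum\nu_ie_iv_i/2}\prod_{\nu_i=1,\ \nu_j=-1}(v_i-v_j)^{-e_ie_j}.
\end{equation}

Multiply by the product formulas for the two Cauchy determinants. The difference of two unprimed, or of two primed, variables with opposite signs cancels. What remains is, up to a sign, the product of the Cauchy determinants of the two blocks of $(C(\cdot,\cdot))$, with the correct exponential factor.

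To determine the sign, regard both sides as explicit functions of unrestricted variables. They are antisymmetric in each of the four groups of variables. If some $z_i$ and $u_j$ have the same sign, we may assume $i=j=1$. Taking the residue at $z_1=u_1$ then removes these two variables on both sides. The same applies to the primed variables. As $\kappa=0$, we are reduced to the case where $n=n'$, all $z_i,z_i'$ have sign $\nu$, and all $u_j,u_j'$ have sign $\nu'=-\nu$. Take $z_i'=z_i$ and $u_j'=u_j$ generic in their half-planes. Then (\ref{ratio}) still applies, and $\lim\EX|\mathcal R|^2\ge0$. On the other hand,
\begin{equation}\label{entries}
C(z,-\bar z')=\int_{\nu x>1/2}e^{-x(z+\bar z')}dx,\qquad C(-\bar u',u)=-\int_{\nu'k<1/2}e^{k(u+\bar u')}dk .
\end{equation}
So the determinant in the lemma is a product of two Gram determinants, and it is positive. The lemma follows.
\medskip

We can now define the mollifiers. Let
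\begin{gather*}
I=[-\hf,\hf],\qquad J=\{x:\hf<|x|<1\},\\
\Omega=\{(x_1,x_2,k)\in J^2\times I:\ |x_1|+|x_2|-1<|k|<\hf\}.
\end{gather*}
Let $\psi\in C_c^\infty(J)$ and $\Xi\in C_c^\infty(\Omega)$, with $\Xi$ antisymmetric in $x_1,x_2$. Put
$$
\tilde\psi(z)=\int\psi(x)e^{xz}dx,\qquad\tilde\Xi(z_1,z_2,u)=\iiint\Xi\,e^{x_1z_1+x_2z_2-ku}dx_1dx_2dk,
$$
where $x,x_1,x_2,k$ are restricted to have the signs of $z,z_1,z_2,u$, respectively. These transforms decay rapidly on vertical lines. Let $\int dz$ denote $\frac1{2\pi i}$ times the sum of the upward integrals over $\Re z=\pm2$, and define $\int du$ likewise with $\Re u=\pm1$. Define $M_\psi$ and $M_\Xi$ by
\begin{align}\label{moll}
A_\nu(w)M_\psi(w)&=\int\tilde\psi(z)\Gamma(z,w)\,dz,\\
A_\nu(w)M_\Xi(w)&=\frac12\iiint\tilde\Xi(z_1,z_2,u)\begin{vmatrix}\Gamma(z_1,w)&\Gamma(z_1,u)\\ \Gamma(z_2,w)&\Gamma(z_2,u)\end{vmatrix}dz_1dz_2du .\nonumber
\end{align}
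Here $w$ has sign $\nu$ and $|w|\le\frac12$; the factor $A_\nu(w)$ is common to both sides and is cancelled.

These are short Dirichlet polynomials. Indeed, write $\nu/(z-u)=\int_0^\infty e^{-\nu l(z-u)}dl$ and invert the transforms. This shows that $M_\Xi(w)$ is the sum, over $\nu_1,\nu_2,\nu_3=\pm1$ and $n_1,n_2,n_3\ge1$, of
$$
\frac{\mu(n_1)\mu(n_2)\prod_iX(n_i)^{\nu_i}}{\omega^{\nu_1+\nu_2-\nu_3}\sqrt{n_1n_2n_3}}\int_0^\infty\!\!\int_0^\infty e^{\nu_1jw}\,\Xi_{\nu_3}(x_1+\nu_1j,x_2+\nu_2l,k+\nu_2l)\,dj\,dl .
$$
Here $x_i=\nu_i(\frac12+\frac{\log n_i}L)$ and $k=\nu_3(\frac12-\frac{\log n_3}L)$, and $\Xi_{\nu_3}$ is the part of $\Xi$ where the last variable has sign $\nu_3$. By the definition of $\Omega$, the integral vanishes unless $n_1n_2n_3\le T^{1/2-\eta}$ for some fixed $\eta>0$. In the same way $M_\psi(w)$ is a sum over $n\le T^{1/2-\eta}$ with coefficients $O(n^{-1/2})$.

We substitute $n^{-it}$ for $X(n)$ and put
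$$
G_\psi(w)=\mathcal Z(w)M_\psi(w),\qquad G_\Xi(w)=\mathcal Z(w)M_\Xi(w).
$$
These functions are holomorphic in $w$, and they are $o(T^{1/2})$ by the convexity bound. To each of them we attach three {\it components}: a number $c_0$, a function $c_1$ on $J\times I$, and a function $c_2$ on $J^2\times I^2$. For $G_\psi(w)$ they are
$$
c_0=\int\psi(x)e^{xw}dx,\qquad c_1=\psi(x)e^{kw},\qquad c_2=0 .
$$
For $G_\Xi(w)$ they are $c_0=0$ and
$$
c_1=\int e^{x_1w}\Xi(x_1,x,k)\,dx_1,\qquad c_2=e^{k_1w}\Xi(x_1,x_2,k_2)-e^{k_2w}\Xi(x_1,x_2,k_1).
$$

\begin{Proposition}\label{prop}
Let $G_1(w)$ and $G_2(w')$ be functions of these two types, with components $c_i$ and $c_i'$. Then, uniformly for $|w|,|w'|\le\frac13$, we have $\langle G_1(w)Q(P/V)\rangle\to\mathcal N(Q)c_0$ and
$$
\langle G_1(w)\overline{G_2(w')}Q(P/V)\rangle\to\mathcal N(Q)\Big(c_0\bar c_0'+\int c_1\bar c_1'+\frac14\int c_2\bar c_2'\Big).
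$$
\end{Proposition}

\noindent{\bf Proof.} By the maximum principle we may assume $|w|=\frac12$ and $|w'|=\frac13$. Since $y=T^{o(1)}$, Lemma \ref{transfer} applies to the product of $Q(P/V)$ and the mollifiers. Insert (\ref{moll}), and use Lemma \ref{det} with $u_1=w$, $u_1'=w'$ and dominated convergence. It remains to sum the determinant over the signs of $w,w'$ and to integrate it against the transforms.

Each variable occurs in exactly one factor of each term of the determinant. We may therefore treat the entries separately by Laplace inversion.
\begin{itemize}
\item The entry $C(z,w)$ becomes $\int_{\nu x>1/2}e^{x(w-z)}dx$, where $\nu$ is the sign of $z$. It integrates the corresponding variable $x$ against $e^{xw}$.
\item The entry $C(z,u)$ has the same form. It evaluates $\Xi$ at $k=x$ with $|x|>\frac12$, and so gives zero. The conjugate statements hold for entries with two primed variables.
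\item By (\ref{entries}), $C(z,-\bar z')$ identifies $x$ with $x'$, and $-C(-\bar u',u)$ identifies $k$ with $k'$. The common variable is then integrated.
\item If $w$ or $w'$ takes the place of $u$ or $u'$ in the last entry, it supplies the factor $e^{kw}$ or $e^{k\bar w'}$. This includes the case of both, since the sum of $-C(-\bar w',w)$ over the signs is $\int_Ie^{k(w+\bar w')}dk$.
\end{itemize}
Sort the terms by the number of entries $C(z,-\bar z')$ they contain. Those with none give $c_0\bar c_0'$. Those with one give $\int c_1\bar c_1'$; here the two choices of $z_i$ cancel the factor $\frac12$ in (\ref{moll}), by antisymmetry. Terms with two such entries occur only for two functions $G_\Xi$ and $G_{\Xi'}$. They give
$$
\frac12\iint\Big(\int_Ie^{k(w+\bar w')}dk\int_I\Xi\,\overline{\Xi'}dk-\int_Ie^{kw}\,\overline{\Xi'}dk\int_Ie^{k\bar w'}\Xi\,dk\Big)dx_1dx_2,
$$
which is $\frac14\int c_2\bar c_2'$. The first assertion is the case $n'=0$.
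\medskip

Since the convergence is uniform, the proposition extends to linear combinations $G$ of derivatives at $w=0$, with the corresponding combinations of components. Suppose that these are real, and put $v=\int c_1^2+\frac14\int c_2^2$. Then
\begin{equation}\label{U}
U=\Big|1-\frac{c_0G}{c_0^2+v}\Big|^2\qquad\mbox{satisfies}\qquad\langle U\,Q(P/V)\rangle\to\frac{v}{c_0^2+v}\,\mathcal N(Q).
\end{equation}

We take
\begin{equation}\label{G}
G=G_{\psi_0}(0)+\frac{dG_{\psi_1}}{dw}(0)+G_\Xi(0).
\end{equation}
The numbers $c_0$ and $v$ depend continuously on $\psi_0,\psi_1,\Xi$ in mean square. We may thus compute with functions that are not smooth and approximate them afterwards. For $x\in J$ write $r=2|x|-1$, and let
\begin{align*}
m_1(x)&=\int_Ik^2\big(|k|-\tfrac r2\big)_+dk=\frac{3-4r+r^4}{96},\\
m_2(x)&=\int_Ik^2\big(|k|-\tfrac r2\big)_+^2dk=\frac{6-15r+10r^2-r^5}{480}.
\end{align*}
Choose $\psi_0=1$ and $\psi_1=12x+288xm_1(x)$ on $J$, and $\Xi=12(x_1-x_2)k$ on $\Omega$. Then $\int\Xi(x_1,x,k)dx_1=-24xk(|k|-\frac r2)_+$. Consequently
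\begin{align*}
c_0&=\int_J(\psi_0+x\psi_1)\,dx=8+288\int_Jx^2m_1\,dx,\\
c_1&=1+12xk-24xk\big((|k|-\tfrac r2)_+-12m_1(x)\big).
\end{align*}
The last term of $c_1$ is orthogonal to $1$ and $k$ on $I$, and $\Xi$ is odd in $k$. Hence
$$
\int c_1^2=8+576\int_Jx^2(m_2-12m_1^2)\,dx,\qquad\frac14\int c_2^2=\frac12\int_\Omega\Xi^2=288\int_Jx^2m_1\,dx .
$$
Using $\int_Jx^2(\cdots)dx=\frac14\int_0^1(1+r)^2(\cdots)dr$, we find
$$
288\int_Jx^2m_1\,dx=\frac{211}{140},\qquad576\int_Jx^2(m_2-12m_1^2)\,dx=\frac{421}{560}-\frac{11689}{18480}=\frac{551}{4620}.
$$
Thus $c_0=\frac{1331}{140}$ and $v=\frac{1331}{140}+\frac{551}{4620}$, which gives $v/(c_0^2+v)=0.096252\ldots$.

Fix smooth approximations, and denote the resulting function (\ref{U}) by $U_2$. We have proved that
\begin{equation}\label{U2}
\langle U_2\,Q(P/V)\rangle\to d\,\mathcal N(Q)\qquad\mbox{with}\quad d<0.09626 .
\end{equation}
If $\frac12+ig$ is a multiple zero, then $G=0$ at $t=g$, and so $U_2(g)=1$. Take $Q=1$, let $\Phi$ approximate the characteristic function of $[1,2]$, and add up dyadic intervals. This proves Theorem \ref{gram}.

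\section{Proof of Theorem \ref{main}}

Fix $\Phi,f,\eps,K$ and $\delta$. Write $\sum'_g$ for a sum over the shifted Gram points in the window of $t$. If $H(g)=O(T)$, then termwise integration gives
\begin{equation}\label{fub}
\E\sum\nolimits'_gH(g)=(K+2)\langle H\rangle+o(1).
\end{equation}
By Proposition \ref{prop} and Cauchy's formula, $\langle\max_{|w|\le1/4}|G_*(w)|^2\rangle\ll1$ for each of the three functions $G_*$ in (\ref{G}). Remove from $\mathcal G_T$ a further set of probability at most $\delta$. By (\ref{fub}) we may then assume that these functions are bounded on $|w|\le\frac14$, independently of $T$, at every $g$ in the window of every $t\in\mathcal G_T$.

We claim that, for large $T$ and all $t\in\mathcal G_T$ with $P(t)\ge\eps V$,
\begin{equation}\label{key}
3\mathcal S(t)\ge\tr(6W-W^2)-6\mathcal E(t)-2n^+(t)-4\sum\nolimits'_gU_2(g)-1 .
\end{equation}
Suppose that this fails along a sequence of pairs $(T,t)$ with $T\to\infty$. By Lemma \ref{local} we may assume that $Z_t/M_t\to F\not\equiv0$ and that $b_t$ converges. Let $\xi$ run through the finitely many distinct zeros of $F$ with $0\le\Re\xi\le K$, and let $m_\xi$ be their multiplicities. Let $r$ be the number of pairs of non-real $\xi$, and $r'$ the number of special $\xi$ with $m_\xi\ge2$.

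For large $T$, every $z_\rho$ with $0\le\Re z_\rho\le K$ is among the zeros of $Z_t$ which tend to some $\xi$. All the latter zeros lie in the window. Hence $\sum m_\xi\le n^+(t)$ and
$$
W=\sum_\xi m_\xi v_\xi v_\xi^{\mathsf T}+E,\qquad\|E\|_1\le\mathcal E(t)+o(1).
$$
A conjugate pair contributes $2m_\xi\big((\Re v_\xi)(\Re v_\xi)^{\mathsf T}-(\Im v_\xi)(\Im v_\xi)^{\mathsf T}\big)$, which has at most one positive eigenvalue. It contributes at least $2$ to $\sum m_\xi$. So Lemma \ref{matrix} yields
$$
\tr(6W-W^2)-6\mathcal E(t)-2n^+(t)\le\sum_{\xi\in\R}(\chi(m_\xi)-2m_\xi)+5r+o(1).
$$
Now $\chi(m)-2m$ equals $4$ for $m=2$ and is at most $3$ for all other integers $m\ge1$. By Lemma \ref{cluster} (i)--(iii), the right-hand side is at most $3\mathcal S(t)+4r'+o(1)$.

If $\xi$ is special, there is a shifted Gram point $g$ whose coordinate tends to $\xi$. At this point the functions $G_*(w)$ are uniformly bounded, and they have at least $m_\xi$ zeros tending to $w=0$. Their derivatives of order less than $m_\xi$ at $w=0$ therefore tend to zero. For $m_\xi\ge2$ this means that $U_2(g)\to1$. Hence $r'\le\sum'_gU_2(g)+o(1)$. This is a contradiction, and (\ref{key}) is proved.

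We average (\ref{key}) over the $t\in\mathcal G_T$ with $P(t)\ge\eps V$. Since $\tr(6W-W^2)\le9K$, the restriction to $\mathcal G_T$ costs $O(\delta K)$ in Lemma \ref{weil}. By (\ref{fuj}), the term $n^+(t)$ contributes at most $q_\eps K+O(\sqrt{\log K})$. By Lemma \ref{local} (i), all $g$ which occur have $P(g)\ge0$. Thus (\ref{fub}), (\ref{U2}) and Lemma \ref{mom} show that $\sum'_gU_2(g)$ contributes at most $\frac12(K+2)d+o(1)$.

Adding the contribution of the $t$ with $P(t)\le-\eps V$ from Lemma \ref{local} (ii), we obtain
$$
\liminf_{T\to\infty}\frac{\E\,\mathcal S(t)}K\ge q_\eps+\frac{(4-C_f)q_\eps-2d}3-O\Big(\delta+\frac{\sqrt{\log K}}K\Big).
$$
The implied constant depends only on $f$ and $\Phi$. On the other hand,
$$
\E\,\mathcal S(t)\le\frac{2\pi(K+2)}{TL}\,(\max\Phi)\,\big(N_a^*(2T+1)-N_a^*(T-1)\big).
$$
Let $\delta,\eps\to0$ and $K\to\infty$, and then let $\max\Phi\to1$ and $C_f\to C_0$. Adding up dyadic intervals gives
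\begin{equation}\label{final}
\liminf_{T\to\infty}\frac{N_a^*(T)}{N_a(T)}\ge\frac{7-C_0-4d}6>\frac{7-1.3275-0.38504}6>0.8812 .
\end{equation}
Theorem \ref{main} is proved.

\section{Proof of Theorem \ref{rh}}

All $z_\rho$ are now real. By Lemma \ref{cluster} (iv), only special $\xi$ give rise to multiple $a$-points. Counted with multiplicity, there are at most $2$ of these if $m_\xi$ is $2$ or $3$, by part (iii), and at most $m_\xi$ in general.

To bound the higher multiplicities, let $h$ be a real polynomial of degree $j-1$. Apply (\ref{U}) to $G=h(d/dw)G_\psi(w)|_{w=0}$, where $\psi$ approximates $h$ on $J$. In the limit $c_0=\int_Jh^2$ and $c_1=h(x)h(k)$. So we obtain a function $U_j$ which satisfies (\ref{U2}) with a constant arbitrarily close to
$$
d_j=\int_Ih^2\Big/\int_{-1}^1h^2
$$
in place of $d$. The choice $h=20x^3-3x$ gives $d_4=\frac1{506}$. For $j\ge5$ we take $h=x^{j-1}$, so that $d_j=2^{1-2j}$ and $\sum_{j\ge5}d_j=\frac1{384}$.

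Shrink $\mathcal G_T$ as before, so that the functions $G_\psi$ belonging to $4\le j\le K^2$ are bounded as well. Then $U_j(g)\to1$ at a special $\xi$ with $m_\xi\ge j$. The multiplicities exceeding $K^2$ add up to at most $n^+(t)^2/K^2$. The argument for (\ref{key}) now gives
$$
\mathcal S(t)\ge n(t)-\sum\nolimits'_g\Big(2U_2(g)+2U_4(g)+\sum_{5\le j\le K^2}U_j(g)\Big)-\frac{n^+(t)^2}{K^2}-1
$$
for large $T$ and all $t\in\mathcal G_T$ with $P(t)\ge\eps V$. Averaging as in Section 4, with the help of (\ref{fuj}), we obtain
$$
\liminf_{T\to\infty}\frac{N_a^*(T)}{N_a(T)}\ge1-d-\frac1{506}-\frac1{768}>0.9004 .
$$

Finally, the zeros which tend to a special $\xi$ satisfy $\sin(\vartheta(\gamma)+\phi)\to0$. Hence, for each fixed $\eta>0$, large $T$ and the same $t$,
$$
\mathcal S(t)\ge n(t)-\#\{\rho\mbox{ in the window}:|\sin(\vartheta(\gamma)+\phi)|<\eta\}.
$$
Under (\ref{hyp}), the mean of the last term tends to zero as $T\to\infty$ and then $\eta\to0$. The same averaging yields $N_a^*(T)\sim N_a(T)$, and Theorem \ref{rh} is proved.

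\section{Concluding remarks}

i) Without the piece $G_\Xi$, the choice $\psi_0=1$, $\psi_1=12x$ gives $d=\frac19$ in the limit, and the proportion $0.8713$ in (\ref{final}). Our $\Xi$ was chosen so that all integrals can be done by hand; we do not claim that it is optimal.
\medskip

ii) Two configurations separate Theorem \ref{main} from the conjecture of \cite{gs}. The first is a cluster of zeros at a shifted Gram point. If $d$ could be replaced by zero, then (\ref{final}) would give $0.945$. The second is a cluster elsewhere which contains zeros off the critical line. The simplest example consists of three zeros, and it reflects the fact that a real cubic polynomial may have non-real critical values. The two hypotheses of Theorem \ref{rh} dispose of these two configurations. We do not know how to exclude either of them unconditionally.

\end{document}
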